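\documentclass[11pt,a4paper,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{denot}[thm]{Notations}
\newtheorem{hypot}[thm]{Hypothesis}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\renewcommand{\Pr}{\mathrm{P}}
\newcommand{\Ex}{\mathrm{E}}
\newcommand{\CG}{\Gamma}
\newcommand{\Lap}{\mathcal{L}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\Gs}{\mathcal{G}}
\newcommand{\Ev}{\mathcal{A}}
\newcommand{\Fam}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
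\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ind}{\mathbf{1}}

\title{Infinite and macroscopic cycles of the interchange process on non-amenable graphs and expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
I study the random permutation $\pi_T$ produced at time $T$ by the interchange (random stirring) process on a graph of bounded degree with positive Cheeger constant. For all $T$ above a threshold independent of the size of the graph, I prove that:
\begin{itemize}
\item if the graph is infinite, then $\pi_T$ a.s.\ has an infinite cycle, and a given vertex lies in a cycle of length $k$ with probability at most $e^{-cTk}$;
\item if the graph has $n$ vertices, then, in expectation, all but an arbitrarily small fraction of them lie in cycles of length at least $\delta n$.
\end{itemize}
The first statement is the analogue of T\'oth's conjecture for all non-amenable graphs of bounded degree. No symmetry, large degree or large girth is assumed. Closed trajectories are estimated with the weights of Gabber's lemma. To apply these weights to interacting particles, I show that a finite cycle splits into almost independent blocks whose shapes are cheap to guess (thms.~\ref{cover} and~\ref{hits}).
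\end{abstract}

\section{Introduction}

Let $\CG$ be a connected simple graph of bounded degree, with one particle on each vertex. Attach to the edges independent Poisson clocks of rate $1$. Whenever a clock rings, exchange the particles at the two ends of its edge. This is the \emph{interchange process}. Write $\pi_T(x)$ for the position at time $T$ of the particle that started at $x$. Then $\pi_T$ is a random permutation of the vertices, and I denote by $C_T(x)$ its cycle through $x$.

\begin{df}
For infinite $\CG$, put
$$T_\infty(\CG):=\inf\{T_0:\textrm{for every $T\ge T_0$, $\pi_T$ a.s.\ has an infinite cycle}\}.$$
\end{df}

Each cycle is contained in a cluster of the bond percolation formed by the edges that have rung. So all cycles are finite for small $T$. There is no such comparison in the other direction, because an additional ring may split a cycle as well as merge two. The following conjecture arose from T\'oth's representation of the quantum Heisenberg ferromagnet.

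\begin{conj}[\cite{Toth}]\label{conjToth}
If $d\ge3$, then $T_\infty(\mathbb{Z}^d)<\infty$.
\end{conj}

The heuristic behind it is that a cycle resembles a random walk, and a transient walk need not close up. It therefore predicts the same for the following graphs.

\begin{df}
The \emph{Cheeger constant} of $\CG$ is $h(\CG):=\inf|\partial K|/|K|$. Here $\partial K$ is the set of edges leaving $K$, and $K$ ranges over the non-empty finite vertex sets containing at most half of the vertices. An infinite graph with $h(\CG)>0$ is \emph{non-amenable}. A family of finite graphs with bounded degrees and with $h$ bounded away from $0$ is a family of \emph{expanders}.
\end{df}

Infinite cycles were first found by Angel \cite{Ang}, on regular trees of degree at least $5$ and for $T$ in a bounded interval. Hammond \cite{Ham1} proved $T_\infty<\infty$ for trees in which each vertex has at least two offspring, and in \cite{Ham2} he proved a sharp transition on regular trees of high degree. Elboim and Sly \cite{ES} proved conjecture~\ref{conjToth} for $d\ge5$. These proofs use, respectively, the absence of loops and the Euclidean geometry.

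On finite graphs one asks for cycles whose length is proportional to the number $n$ of vertices. They were found on the complete graph by Schramm \cite{Sch}, on Hamming graphs by Adamczak, Kotowski and Mi\l o\'s \cite{AKM}, and on random regular graphs by Poudevigne \cite{Pou}. On general graphs, Alon and Kozma \cite{AK} obtain them after a time governed by the mixing time, which for expanders is of order $\log n$.

As far as I know, the problem has been open for general non-amenable graphs, and for general expanders at bounded times. The two main theorems settle both cases.

\begin{thm}\label{maininf}
For all $\Delta$ and $h>0$ there are $T_0,c>0$ with the following property. If $\CG$ is infinite, has degrees at most $\Delta$ and $h(\CG)\ge h$, then for every $T\ge T_0$, every vertex $o$ and every $k\ge1$,
$$\Pr(|C_T(o)|=k)\le e^{-cTk}.$$
Moreover, $T_\infty(\CG)\le T_0$.
\end{thm}

\begin{thm}\label{mainfin}
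For all $\Delta$ and $h,\alpha>0$ there are $T_0,\delta>0$ with the following property. If $\CG$ has $n<\infty$ vertices, degrees at most $\Delta$ and $h(\CG)\ge h$, then for every $T\ge T_0$,
$$\Ex\,\#\{x:|C_T(x)|\le\delta n\}\le\alpha n.$$
\end{thm}

They are proved in sections \ref{secgen} and \ref{secfin}, with the help of two tools established in the appendices.

\begin{rem}
The bound of theorem~\ref{maininf} is optimal up to the value of $c$. Take a simple path with $k$ vertices starting at $o$. If each of its edges rings exactly once and no other edge touching it rings, then $|C_T(o)|=k$. For $T\ge1$ this has probability at least $e^{-\Delta Tk}$. In theorem~\ref{mainfin} the time cannot tend to $0$, by the comparison with percolation.
\end{rem}

The starting point is the method by which Czajkowski \cite{Cz} proved $p_{\mathrm c}<p_{\mathrm u}$ for percolation on reflection groups in $\mathbb{H}^3$. Following Nagnibeda \cite{Nag}, he bounds the growth of closed paths by Gabber's lemma, that is, by positive weights on oriented edges which are inverted when an edge is reversed. He concludes that closed paths are too rare to compete with paths going to infinity.\footnote{The inequality $p_{\mathrm c}<p_{\mathrm u}$ has since been obtained much more generally \cite{Hut,CS,OAI}. These results do not apply here, as an infinite cluster of edges that have rung need not contain an infinite cycle.} A finite cycle of $\pi_T$ is a closed path too, and such weights give at once an introductory version of theorem~\ref{maininf}, proved in section~\ref{secbasic}:

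\begin{thm}\label{basic}
In the setting of theorem~\ref{maininf}, put $\lambda=h^2/(4\Delta)$. Then for every fixed finite vertex set $S$ and every $T>0$,
$$\Pr(\pi_T(S)=S)\le e^{-\lambda T|S|}.$$
\end{thm}

The set $C_T(o)$ is not fixed, however, and it has too many possible values for a union bound. One may instead reveal its particles one after another, as in \cite{Ang,ES}, but then a particle can be trapped by trajectories revealed earlier. I combine the two approaches. Particles that meet early are grouped into blocks, and the shapes of the blocks are guessed by a union bound. The blocks are then revealed one after another. At a suitable time scale, the guess costs much less than the spectral gap gains.

\section{Preliminaries}\label{secprelim}

\begin{hypot}\label{hyp}
From now on, $\CG=(V,E)$ is connected and simple, its degrees are at most $\Delta\ge2$, and $h(\CG)\ge h>0$. I put $n=|V|\le\infty$ and $\lambda=h^2/(4\Delta)$, and I fix a vertex $o$.
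\end{hypot}

\begin{denot}
The rings form a Poisson process $\omega$ on $E\times[0,\infty)$. The right-continuous trajectory of the particle started at $x$ is $X^x_t=\pi_t(x)$. I call this particle simply $x$, and $J_x(t)$ is the number of its jumps up to time $t$. A single trajectory is a continuous-time random walk with symmetric transition kernel $p_t=e^{-t\Lap}$, where $\Lap g(x)=\sum_{y\sim x}(g(x)-g(y))$. I write $p_t(x,K)=\sum_{y\in K}p_t(x,y)$. Note that a ball of radius $R$ has at most $\Delta^{R+1}$ vertices.
\end{denot}

By Cheeger's inequality (see \cite[chap.~6]{LP}), $\Lap\ge h^2/(2\Delta)=2\lambda$ on $\ell^2(V)$ if $n=\infty$. If $n<\infty$, the same holds on the orthogonal complement of the constants. In both cases, for finite $S,K\subseteq V$,
\begin{equation}\label{l2}
\sum_{x\in S}p_t(x,K)\le e^{-\lambda t}\sqrt{|S||K|}+\frac{|S||K|}{n}.
\end{equation}

\begin{lem}[Liggett, {\cite[prop.~VIII.1.7]{Lig}}]\label{Lig}
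For finite $S\subseteq V$ and $g:V\to[0,\infty)$,
$$\Ex\prod_{x\in S}g(X^x_t)\le\prod_{x\in S}p_tg(x).$$
\end{lem}

This is the comparison of symmetric exclusion with independent walks, applied to a product function. Unbounded $g$ is covered by monotone convergence.\footnote{The reason for the inequality is that, on $\prod_i g(x_i)$, the generator of independent walks exceeds that of the interchange process by one term for each adjacent pair $x_i\sim x_j$, namely $(g(x_i)-g(x_j))^2$ times the remaining factors.} By time reversal, $\pi_t^{-1}$ has the law of $\pi_t$. So taking $g=\ind_S$ gives, for finite $F\subseteq V$,
\begin{equation}\label{negcor}
\Pr(F\subseteq\pi_t(S))\le\prod_{y\in F}p_t(y,S).
\end{equation}

I also need a version for hitting events.

\begin{lem}\label{catch}
Let $K_m\subseteq V$ be given for finitely many integers $m\ge0$. Call a particle \emph{caught} if, for some $m$, it visits $K_m$ during $[m,m+1)$. Let $u(x)$ be the probability that $x$ is caught, and let $N$ be the number of caught particles in a fixed finite set $S$. Then for $a\ge0$,
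$$\Ex\,e^{aN}\le\exp\Big(e^a\sum_{x\in S}u(x)\Big).$$
\end{lem}

\begin{proof}
First suppose that particles can be caught only at the times of a finite grid $0=s_0<\dots<s_l$. Define $w_j(y)$ as follows: for a random walk which is at $y$ at time $s_j$, it is the expectation of the variable equal to $e^a$ if the walk is caught at one of the times $s_j,\dots,s_l$, and to $1$ otherwise. Thus $w_j(y)=e^a$ if a walk at $y$ is caught at time $s_j$. Otherwise $w_j(y)=p_{s_{j+1}-s_j}w_{j+1}(y)$ for $j<l$, and $w_l(y)=1$.

Let $S^j$ be the set of particles of $S$ not caught before $s_j$, and put
$$M_j=e^{a|S\setminus S^j|}\prod_{x\in S^j}w_j(X^x_{s_j}).$$
Apply lemma~\ref{Lig} at time $s_j$ to the particles of $S^{j+1}$. It shows that $(M_j)$ is a supermartingale. Since $M_l=e^{aN}$, we get $\Ex\,e^{aN}\le\prod_{x\in S}w_0(x)\le\prod_{x\in S}(1+e^au(x))$. Now refine the grid dyadically. The trajectories are right-continuous and piecewise constant, so monotone convergence gives the lemma.
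\end{proof}

\begin{lem}\label{jumps}
For a fixed finite set $S$, fixed times $t_x$ ($x\in S$) and $b\ge0$,
$$\Ex\exp\Big(b\sum_{x\in S}J_x(t_x)\Big)\le\exp\Big(\Delta e^{2b}\sum_{x\in S}t_x\Big).$$
\end{lem}

\begin{proof}
Let $N$ count the rings that move some $x\in S$ no later than $t_x$. Given the past, such rings occur at time $t$ at rate at most $\Delta\,\#\{x:t_x\ge t\}$. So $N$ is dominated by a Poisson variable with mean $\Delta\sum t_x$. A ring moves two particles, hence $\sum J_x(t_x)\le2N$.
\end{proof}

\section{Description of the cycle and of its explorations}\label{secexpl}

\begin{hypot}\label{hypC}
Fix $T\ge1$ and a deterministic permutation $\sigma$ of $V$. Let $C$ be the cycle of $\sigma\circ\pi_T$ through $o$, and put $J(C)=\sum_{x\in C}J_x(T)$. The \emph{orbit} is the sequence $o,\ \sigma\pi_T(o),\ (\sigma\pi_T)^2(o),\dots$ (In section~\ref{secgen}, $\sigma$ is the identity. In section~\ref{secfin} it stands for the part of the process preceding the last $T$ units of time.)
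\end{hypot}

\begin{df}
An \emph{exploration of size $k$} consists of positive integers $k_1,\dots,k_m$ with sum $k$ and of a measurable rule working in $m$ steps. At step $i$, the rule sees the trajectories on $[0,T]$ of the particles of $S_1\cup\dots\cup S_{i-1}$, which I call the \emph{earlier} particles. It then either gives up, or names an ordered set $S_i$ of $k_i$ new vertices, the $i$-th \emph{block}. The exploration is \emph{complete} if the rule never gives up.

Two particles \emph{touch by time $r$} if at some moment of $[0,r]$ they are at distance at most $1$. An exploration \emph{captures $C$ at scale $r$} if it is complete, $S_1\cup\dots\cup S_m=C$, and no two particles from different blocks touch by time $r$.
\end{df}

Whether an exploration captures $C$ depends only on the trajectories it has revealed. I now construct these trajectories in a convenient way.

For finite $U\subseteq V$, let $\Reg(U)$ be the set of pairs $(e,t)$, $0<t\le T$, such that $e$ is incident to $X^x_{t-}$ for some $x\in U$. The trajectories of $U$ on $[0,T]$ determine $\Reg(U)$ and the rings in it. Conditionally on these trajectories, the rings outside $\Reg(U)$ form a Poisson process there. Indeed, replace those rings by the rings of an independent copy of $\omega$. This does not change the trajectories of $U$. As $\Reg(U)$ is predictable, the new point process has the same compensator as $\omega$, so it is again Poisson.

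The event that the first $i-1$ blocks are given sets with union $U$ is determined by the trajectories of $U$. So the same description holds for the random region $\Reg_{i-1}=\Reg(S_1\cup\dots\cup S_{i-1})$. Consequently, the following construction gives the revealed trajectories their correct joint law.

\begin{df}\label{free}
Let $\omega^1,\dots,\omega^m$ be independent copies of $\omega$, and let $\Gs_i=\sigma(\omega^1,\dots,\omega^i)$. At step $i$, obtain the trajectories $X^x$, $x\in S_i$, from the rings already found in $\Reg_{i-1}$ together with the rings of $\omega^i$ outside $\Reg_{i-1}$. The \emph{free trajectory} $Y^x$ of $x\in S_i$ is its trajectory in the interchange process driven by $\omega^i$ alone.
\end{df}

Probabilities concerning one fixed exploration will be computed in this construction. Given $\Gs_{i-1}$, the set $S_i$ is deterministic and its free trajectories are those of an ordinary interchange process. So the lemmas of section~\ref{secprelim} can be applied to one block after another, and the resulting bounds multiply.

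\begin{df}\label{dfhit}
Fix a scale $r\le T$ and an integer $R\ge1$. For integers $l$ with $\lfloor r\rfloor\le l\le T$, let $K^i_l$ be the set of vertices within distance $R$ of a vertex visited during $[l,l+1)\cap[0,T]$ by some $X^y$, $y\in S_1\cup\dots\cup S_{i-1}$. A particle $x\in S_i$ is \emph{hit} if, for some such $l$, $Y^x$ visits $K^i_l$ during $[l,l+1)$. The number of hit particles in all blocks is denoted by $H$.
\end{df}

\begin{lem}\label{agree}
Suppose that the exploration captures $C$ at scale $r$. Then $X^x=Y^x$ on $[0,r]$ for all $x\in C$. If $x$ is not hit, then $X^x=Y^x$ on $[0,T]$.
\end{lem}

\begin{proof}
For $x\in S_i$, the configurations driving $X^x$ and $Y^x$ differ only in $\Reg_{i-1}$. Suppose that the two trajectories first differ at time $t\le T$. Then an edge incident to their common position at time $t-$ is also incident to the position of an earlier particle. So, during a time interval just before $t$, both trajectories are within distance $1$ of that particle. If $t\le r$, this contradicts the definition of capturing. If $t>r$, then $x$ is hit.
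\end{proof}

\begin{lem}\label{total}
For $k\ge1$ we have $\Pr(|C|=k,\ J(C)>6\Delta kT)\le e^{-kT}$.
\end{lem}

\begin{proof}
Explore the first $k$ points of the orbit as blocks of size one, giving up if a point repeats. Let $N$ be the number of rings that move an explored particle. A ring which moves the $i$-th particle and no earlier one is a ring of $\omega^i$. Given $\Gs_{i-1}$, such rings occur at rate at most $\Delta$. Hence $\Ex[e^N;\textrm{complete}]\le e^{(e-1)\Delta kT}$. On $\{|C|=k\}$ the exploration is complete and $J(C)\le2N$. Markov's inequality now gives the bound $e^{-(4-e)\Delta kT}$.
\end{proof}

\section{A basic approach}\label{secbasic}

In this section $\CG$ is infinite.

\subsection{Gabber's weights}

\begin{lem}\label{Gab}
There is a function $f:V\to(0,\infty)$ such that $p_tf\le e^{-\lambda t}f$ for all $t\ge0$, and $f(y)\le\Delta f(x)$ whenever $x\sim y$.
\end{lem}

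\begin{proof}
Put $f(x)=\int_0^\infty e^{\lambda s}p_s(x,o)\,\mathrm{d}s$. The integral converges because $\Lap\ge2\lambda$, and it is positive because $\CG$ is connected. The first property follows by shifting $s$. Also $\Lap f=\lambda f+\ind_{\{o\}}\ge0$, so $\sum_{y\sim x}f(y)\le\Delta f(x)$.
\end{proof}

\begin{rem}
Give the oriented edge from $x$ to $y$ the weight $f(y)/f(x)$. Reversing an edge inverts its weight, and the weights of the edges leaving $x$ sum to at most $\deg(x)-\lambda$. For regular graphs these are the assumptions of Gabber's lemma in the form used in \cite{Cz}. The product of the weights along a closed path is $1$, while along a random walk its expectation decays exponentially.
\end{rem}

\begin{exmp}
Let $\CG$ be the standard Cayley graph of the reflection group of a Coxeter polyhedron in $\mathbb{H}^3$ with $N\ge7$ faces. By \cite[section~4]{Cz}, its adjacency operator has norm at most $2\sqrt{3(N-3)}$. Since $|\partial K|=\langle\ind_K,\Lap\ind_K\rangle$, this gives $h(\CG)\ge(\sqrt{N-3}-\sqrt3)^2$. So theorem~\ref{maininf} holds for all these graphs, with constants depending only on $N$.
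\end{exmp}

\subsection{The proof}

\begin{thm*}[recalled theorem \ref{basic}]
For every fixed finite $S\subseteq V$ we have $\Pr(\pi_T(S)=S)\le e^{-\lambda T|S|}$.
\end{thm*}

\begin{proof}
By lemmas \ref{Lig} and \ref{Gab},
\begin{equation}\label{prodf}
\Ex\prod_{x\in S}\frac{f(X^x_T)}{f(x)}\le e^{-\lambda T|S|}.
\end{equation}
If $\pi_T(S)=S$, the product equals $1$.
\end{proof}

\section{The general non-amenable case}\label{secgen}

The passage from a fixed set to the random set $C$ rests on two tools. Both are valid under hypotheses \ref{hyp} and \ref{hypC}, for finite as well as infinite $\CG$. The first says that $C$ is captured by one of relatively few explorations.

\begin{thm}\label{cover}
There is $B=B(\Delta)\ge1$ with the following property. Let $q\ge2$ and $k\ge1$ be integers, let $T\ge q^q$, and put $r_j=q^{j-q}T$. Then there are families $\Fam_1,\dots,\Fam_q$ of explorations of size $k$ such that $|\Fam_j|\le\exp(Br_jk/q)$ and
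$$\Pr\big(|C|=k,\textrm{ and for no $j$ does a member of $\Fam_j$ capture $C$ at scale $r_j$}\big)\le2q\exp(-q^{-q}Tk).$$
\end{thm}

The proof is in appendix~\ref{appcover}. The second tool says that few particles are hit.

\begin{thm}\label{hits}
Let $\eps\in(0,1)$ and let $R\ge1$, $q\ge2$ be integers. Suppose that $T$ is large enough in terms of $\Delta,h,\eps,R,q$. Then for $r\in[q^{-q}T,T]$ and $k\le e^{-2\lambda T}n$, every exploration of size $k$ satisfies
$$\Pr\big(\textrm{it captures $C$ at scale $r$},\ J(C)\le6\Delta kT,\ H\ge\eps k\big)\le e^{-\eps\lambda rk/4}.$$
\end{thm}

The proof is in appendix~\ref{apphits}. I use theorem~\ref{cover} in the following form.

\begin{cor}\label{union}
Let $\gamma>0$, $q\ge\max(2,2B/\gamma)$ and $T\ge q^q$. Let $\Ev$ be an event defined in terms of the trajectories of the particles of $C$. Suppose that for all $r\in[q^{-q}T,T]$ and all explorations of size $k$,
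$$\Pr(\textrm{the exploration captures $C$ at scale $r$},\ \Ev)\le2e^{-\gamma rk}.$$
Then $\Pr(|C|=k,\ \Ev)\le4q\exp(-q^{-q}Tk)$.
\end{cor}

\begin{proof}
In the union bound, the family $\Fam_j$ contributes at most $2\exp(-\gamma r_jk/2)$. This is at most $2\exp(-q^{-q}Tk)$, because $\gamma/2\ge1/q$ and $r_j/q\ge q^{-q}T$.
\end{proof}

For the rest of this section, $\CG$ is infinite and $\sigma$ is the identity, so that $C=C_T(o)$. Nothing has been said yet about where the hit particles go. The next lemma shows that a few particles cannot go far.

\begin{lem}\label{few}
For every $\beta>0$ there is $\eps=\eps(\Delta,\beta)\in(0,\frac14]$ such that for all $k\ge1$,
$$\Pr\Big(|C|=k,\ J(C)\le6\Delta kT,\ \exists I\subseteq C:\ |I|\le\eps k,\ \sum_{x\in I}J_x(T)\ge\beta kT\Big)\le e^{-kT}.$$
\end{lem}

\begin{proof}
The trajectories of the particles of $C$, concatenated in the order of the orbit, form a walk from $o$ with $J(C)$ steps which visits all of $C$. So, on the event in question, $I$ is a subset of the range of a walk from $o$ with $\lfloor6\Delta kT\rfloor$ steps. There are at most $(2\Delta)^{6\Delta kT+1}$ such subsets. For a fixed set $I$ with $|I|\le\eps k$, lemma~\ref{jumps} gives
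$$\Pr\Big(\sum_{x\in I}J_x(T)\ge\beta kT\Big)\le\exp\big((-b\beta+\Delta e^{2b}\eps)kT\big).$$
Choose $b$ with $b\beta=(6\Delta+1)\log(2\Delta)+2$, and then $\eps=\min(\frac14,e^{-2b}/\Delta)$.
\end{proof}

\begin{thm*}[recalled theorem \ref{maininf}]
There are $T_0,c>0$, depending only on $\Delta$ and $h$, such that $\Pr(|C_T(o)|=k)\le e^{-cTk}$ for all $T\ge T_0$ and $k\ge1$. Moreover, $T_\infty(\CG)\le T_0$.
\end{thm*}

\begin{proof}
Put $\beta=\lambda/(4\log\Delta)$ and take $\eps$ from lemma~\ref{few}. Put $R=1$ and $\gamma=\eps\lambda/4$, and fix an integer $q\ge\max(2,2B/\gamma)$. Below, $T$ is large in terms of these constants.

Let $\Ev$ be the event that $J(C)\le6\Delta kT$ and that $\sum_{x\in I}J_x(T)<\beta kT$ for all $I\subseteq C$ with $|I|\le\eps k$. By lemmas \ref{total} and \ref{few},
\begin{equation}\label{notA}
\Pr(|C|=k,\ \Ev^{c})\le2e^{-kT}.
\end{equation}

Fix an exploration of size $k$ and a scale $r\in[q^{-q}T,T]$. Number the explored particles $x_1,\dots,x_k$, block after block. For a fixed $I\subseteq\{1,\dots,k\}$ put
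$$W_I=\prod_{j\notin I}\frac{f(Y^{x_j}_T)}{f(x_j)}$$
if the exploration is complete, and $W_I=0$ otherwise. Apply \eqref{prodf} to one block after another, conditionally on $\Gs_{i-1}$. This gives $\Ex W_I\le e^{-\lambda T(k-|I|)}$.

Suppose that the exploration captures $C$ at scale $r$, that $\Ev$ holds and that $H<\eps k$. Let $I$ be the set of numbers of the hit particles. Since $\pi_T(C)=C$, we have $\prod_{x\in C}f(X^x_T)/f(x)=1$. So, by lemmas \ref{agree} and \ref{Gab},
$$W_I=\prod_{j\in I}\frac{f(x_j)}{f(X^{x_j}_T)}\ge\Delta^{-\sum_{j\in I}J_{x_j}(T)}\ge\Delta^{-\beta kT}=e^{-\lambda kT/4}.$$
There are at most $2^k$ choices of $I$, and $|I|\le k/4$. By Markov's inequality, the situation just described has probability at most
$$2^ke^{\lambda kT/4}e^{-3\lambda kT/4}\le e^{-\lambda kT/4}\le e^{-\gamma rk}.$$
The case $H\ge\eps k$ contributes at most another $e^{-\gamma rk}$, by theorem~\ref{hits}. So corollary~\ref{union} applies, and together with \eqref{notA} it yields
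$$\Pr(|C|=k)\le4q\exp(-q^{-q}Tk)+2e^{-kT}.$$
For large $T$ this is at most $e^{-cTk}$, with $c=q^{-q}/2$.

Enlarge $T_0$ so that $\sum_{k\ge1}e^{-cT_0k}<1$. Then for $T\ge T_0$ the cycle $C_T(o)$ is infinite with positive probability. Adding or deleting one ring multiplies $\pi_T$ by a transposition. This merges two cycles, splits one, or rewires two infinite ones, so it does not affect the existence of an infinite cycle. That event is therefore insensitive to the clocks of any finite set of edges, and by Kolmogorov's 0-1 law it has probability $1$.
\end{proof}

\section{The case of expanders}\label{secfin}

In this section $n<\infty$, and the function $f$ is not available. I show instead that a short cycle is spread out. Two short cycles passing near each other could be merged into a short cycle which is not spread out, so short cycles must be rare. Merging cycles by an extra transposition is a standard device; see \cite{Sch,Pou}.

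\begin{denot}
Given an integer $R\ge1$, two distinct vertices form a \emph{close pair} if their distance is at most $R$. The number of close pairs contained in $U\subseteq V$ is $\Phi(U)$. I put $D=\Delta^{R+1}$, so that $\Phi(U)\le D|U|$.
\end{denot}

\begin{prop}\label{spread}
Let $\eps\in(0,1)$ and $R\ge1$. There is $T=T(\Delta,h,\eps,R)\ge1$ such that, with $\delta_0=e^{-2\lambda T}$, for every permutation $\sigma$,
$$\sum_{\{x,y\}\textrm{ close}}\Pr(\textrm{$x,y$ lie in one cycle of $\pi_T\circ\sigma$, of length at most $\delta_0n$})\le4D\eps n.$$
\end{prop}

\begin{proof}
Put $\gamma=\eps\lambda/4$, fix $q\ge\max(2,2B/\gamma)$, and let $T$ be large. For $k\le\delta_0n$, let $\Ev$ be the event that $J(C)\le6\Delta kT$ and $\Phi(\pi_T(C))\ge3D\eps k$. Fix an exploration of size $k$ and a scale $r\in[q^{-q}T,T]$.

Let $\nu_i$ be the largest number of disjoint close pairs in $U_i=\{Y^x_T:x\in S_i\}$, and put $u(y)=p_T(y,S_i)$. By \eqref{l2},
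$$\sum_yu(y)^2=\sum_{x\in S_i}p_{2T}(x,S_i)\le2e^{-2\lambda T}k_i.$$
Put $a=\lambda T/2$. Sum \eqref{negcor} over all families of disjoint close pairs, giving a family of $\nu$ pairs the weight $e^{a\nu}$. For large $T$ we obtain
$$\Ex[e^{a\nu_i}\mid\Gs_{i-1}]\le\prod_{\{y,y'\}\textrm{ close}}\big(1+e^au(y)u(y')\big)\le\exp\Big(e^aD\sum_yu(y)^2\Big)\le e^{k_i}.$$
Hence, for large $T$,
\begin{equation}\label{match}
\Pr\Big(\textrm{complete},\ \sum_i\nu_i\ge\eps k\Big)\le e^{k-\eps\lambda Tk/2}\le e^{-\gamma rk}.
\end{equation}

Suppose that the exploration captures $C$ at scale $r$. At most $DH$ close pairs in $\pi_T(C)$ involve the final position of a hit particle. Consider a close pair formed by two particles that are not hit. By lemma~\ref{agree}, both follow their free trajectories. They lie in the same block, as otherwise the later one would be hit at time $T$. So the pair is contained in some $U_i$. Every close pair in $U_i$ meets a largest disjoint family, whence $\Phi(U_i)\le2D\nu_i$. Altogether
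$$\Phi(\pi_T(C))\le DH+2D\sum_i\nu_i.$$
So on $\Ev$ we have $H\ge\eps k$ or $\sum_i\nu_i\ge\eps k$.

By theorem~\ref{hits} and \eqref{match}, corollary~\ref{union} applies. With lemma~\ref{total} it gives
$$\Pr\big(|C|=k,\ \Phi(\pi_T(C))\ge3D\eps k\big)\le4q\exp(-q^{-q}Tk)+e^{-kT}.$$
For large $T$, the sum of the right-hand side over all $k\ge1$ is at most $\eps$. Therefore
$$\Ex\Big[\frac{\Phi(\pi_T(C))}{|C|};\ |C|\le\delta_0n\Big]\le4D\eps.$$
Sum this over the choice of $o$, and note that $\pi_T$ maps the cycles of $\sigma\circ\pi_T$ onto the cycles of $\pi_T\circ\sigma$.
\end{proof}

\begin{thm*}[recalled theorem \ref{mainfin}]
For every $\alpha>0$ there are $T_0,\delta>0$, depending only on $\Delta,h,\alpha$, such that $\Ex\,\#\{x:|C_T(x)|\le\delta n\}\le\alpha n$ for all $T\ge T_0$.
\end{thm*}

\begin{proof}
Choose, in this order, an integer $R\ge4/\alpha$ and numbers $\theta,\eps\in(0,1)$ such that
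$$2D(R+1)\Delta\theta\le\frac\alpha4,\qquad8D\eps\big(1+(2R)!\,\theta^{-2R}\big)\le\frac\alpha4.$$
Take $T$ and $\delta_0$ from proposition~\ref{spread}, and put $T_0=T$, $\delta=\min(\delta_0/2,1/R)$. If $n<R$, then $\delta n<1$ and there is nothing to prove. So let $n\ge R$.

For $T'\ge T$, the permutation $\pi_{T'}$ has the law of $\pi_T\circ\sigma$, where $\sigma$ is an independent copy of $\pi_{T'-T}$. Condition on $\sigma$. Let $Z$ be the set of vertices in cycles of $\pi_T\circ\sigma$ of length at most $\delta n$. It suffices to show that $\Ex|Z|\le\alpha n$.

Let $\{x,y\}$ be a close pair, and let $s_{xy}$ be its term in the sum of proposition~\ref{spread}. Fix a geodesic from $x$ to $y$, of length $l\le R$. The transposition $(x\,y)$ is the product of a sequence of $2l-1$ transpositions along edges of this geodesic. Consider the rings during $(T-\theta,T]$ on the at most $(R+1)\Delta$ edges touching the geodesic. Let $Q$ be the event that there are none, and $Q'$ the event that they are exactly the above sequence, in the right order. Then
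$$\Pr(Q^c)\le(R+1)\Delta\theta,\qquad\Pr(Q')=\Pr(Q)\frac{\theta^{2l-1}}{(2l-1)!}\ge\Pr(Q)\frac{\theta^{2R}}{(2R)!}.$$

Fix all the other rings. Those in $(T-\theta,T]$ do not touch the geodesic, so passing from $Q$ to $Q'$ multiplies $\pi_T\circ\sigma$ on the left by $(x\,y)$. If on $Q$ the vertices $x,y$ lie in two different cycles contained in $Z$, then on $Q'$ they lie in one cycle of length at most $\delta_0n$. It follows that
$$\Pr(x,y\in Z)\le s_{xy}+(2R)!\,\theta^{-2R}s_{xy}+(R+1)\Delta\theta.$$
Summing over the at most $Dn$ close pairs gives $2\,\Ex\,\Phi(Z)\le\alpha n/2$.

Finally, consider the vertices of $Z$ that belong to no close pair contained in $Z$. The balls of radius $\lfloor R/2\rfloor$ around them are disjoint, and each has at least $R/2$ vertices. So $|Z|\le2n/R+2\Phi(Z)$, and $\Ex|Z|\le\alpha n$.
\end{proof}

\section{Remarks on the role of particular tools}\label{secrems}

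The table shows what is paid and what is gained in the proof of theorem~\ref{maininf}, on the logarithmic scale and per particle.

\begin{center}
\begin{tabular}{|l||c|c|}
\hline
Step&Order of the exponent&Uses expansion\\\hline\hline
Guessing the blocks (thm.~\ref{cover})&$+Br/q$&no\\\hline
Many particles are hit (thm.~\ref{hits})&$-\eps\lambda r$&yes\\\hline
The path closes up (lem.~\ref{Gab})&$-\lambda T$&yes\\\hline
\end{tabular}
\end{center}

The first two exponents are both proportional to $r$. This is why a single scale does not suffice, and why the factor $1/q$ is needed. It comes from the pigeonhole principle over $q$ scales, which also makes $T_0$ very large.

Expansion is essential for the method, because \eqref{l2} is applied to sets about which nothing is known except their sizes. In particular, nothing is proved here about conjecture~\ref{conjToth} on $\mathbb{Z}^3$ or $\mathbb{Z}^4$. Nor do I show that the set of times with infinite cycles is a half-line, or determine the limit law of the cycle lengths on expanders.

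\appendix

\section{Estimate for the number of explorations}\label{appcover}

\begin{thm*}[recalled theorem \ref{cover}]
There is $B=B(\Delta)\ge1$ such that for $q\ge2$, $k\ge1$, $T\ge q^q$ and $r_j=q^{j-q}T$, there are families $\Fam_1,\dots,\Fam_q$ of explorations of size $k$ with $|\Fam_j|\le\exp(Br_jk/q)$ and the following property. The probability that $|C|=k$ and no member of any $\Fam_j$ captures $C$ at scale $r_j$ is at most $2q\exp(-q^{-q}Tk)$.
\end{thm*}

\begin{proof}
\emph{Choice of the scale.} Suppose that $|C|=k$. The relation of touching by time $t$ generates an equivalence relation on the particles of $C$. Call its classes the \emph{$t$-classes}, and let $N(t)$ be their number. The function $N$ is non-increasing, with values in $\{1,\dots,k\}$. So for some $j\in\{1,\dots,q\}$,
$$N(r_{j-1})-N(r_j)\le k/q.$$
Put $r=r_j$, so that $r_{j-1}=r/q\ge1$.

Choose at most $k/q$ pairs of particles, each pair touching by time $r$, which link the $(r/q)$-classes into the $r$-classes. Call the particles in these pairs \emph{marked}. Put $t_x=r$ for marked $x$, and $t_x=r/q$ for the other $x\in C$. At most $2k/q$ particles are marked, so
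\begin{equation}\label{sumt}
\sum_{x}t_x\le3rk/q.
\end{equation}

List the $r$-classes as $S_1,\dots,S_m$, in the order in which the orbit first enters them. Let $v_i$ be the first point of the orbit in $S_i$. Equivalently, $v_i$ is the first point of the orbit outside $S_1\cup\dots\cup S_{i-1}$.

Let $Z_i$ be the set of vertices visited by the particles $x\in S_i$ during their intervals $[0,t_x]$. The class $S_i$ is linked by pairs $x,y$ which touch by time $\min(t_x,t_y)$. Hence $Z_i$ induces a connected subgraph. Also $S_i\subseteq Z_i$ and $|Z_i|\le\sum_{x\in S_i}(1+J_x(t_x))$.

\emph{The code.} Number, once and for all, the edges at each vertex by distinct elements of $\{1,\dots,\Delta\}$. Going round a spanning tree of $Z_i$ gives a walk from $v_i$ with $2|Z_i|-1$ positions which visits all of $Z_i$. For each position write a letter consisting of a \emph{direction} and a \emph{label}:
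\begin{itemize}
\item the direction is $0$ at the initial position, and otherwise it is the number of the edge just used, as seen from the previous vertex;
\item the label is $2$ at the first visit to a marked vertex of $S_i$, it is $1$ at the first visit to an unmarked vertex of $S_i$, and it is $0$ otherwise.
\end{itemize}
Concatenate these words for $i=1,\dots,m$. The result is a word $w$ over an alphabet of $A=3(\Delta+1)$ letters, whose length $\ell$ satisfies
\begin{equation}\label{len}
\ell\le2k+2\sum_xJ_x(t_x).
\end{equation}
The word is \emph{admissible} in the following sense: it begins with direction $0$, every letter with direction $0$ has a non-zero label, there are exactly $k$ non-zero labels, and at most $2k/q$ of them equal $2$.

\emph{The explorations.} To every $j$ and every admissible word $w$ I attach an exploration of size $k$. Cut $w$ into pieces before each letter with direction $0$, and let $k_i$ be the number of non-zero labels in the $i$-th piece. At step $i$, let $v_i$ be the first point of the orbit outside $S_1\cup\dots\cup S_{i-1}$. It is determined by the trajectories already revealed. Follow the directions of the $i$-th piece from $v_i$, and let $S_i$ consist of the vertices at the positions with non-zero labels. Give up if $v_i$ does not exist, if a direction is not available, or if these vertices are not distinct and new. The labels define times $t_x\in\{r_j/q,r_j\}$, which satisfy \eqref{sumt} with $r=r_j$.

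Let $\mathcal{S}(j,w)$ be the event that this exploration captures $C$ at scale $r_j$ and that \eqref{len} holds. If $|C|=k$ and $(j,w)$ is the pair constructed above, then the exploration reproduces the $r_j$-classes of $C$, so $\mathcal{S}(j,w)$ occurs. Thus the events $\mathcal{S}(j,w)$ cover $\{|C|=k\}$.

\emph{Long words are negligible.} Fix $j$ and an admissible $w$ of length $\ell$, and write $r=r_j$. All $t_x$ are at most $r$. So on $\mathcal{S}(j,w)$, by lemma~\ref{agree}, the numbers $J_x(t_x)$ are also the numbers of jumps of the free trajectories. By \eqref{len} they sum to at least $\ell/2-k$. Apply lemma~\ref{jumps} to one block after another, with $b=2(\log A+1)$. Using \eqref{sumt} and $k\le rk/q$, we get
$$\Pr(\mathcal{S}(j,w))\le\exp\big(-b\ell/2+bk+3\Delta e^{2b}rk/q\big)\le A^{-\ell}e^{-\ell}\exp\big((B_0-1)rk/q\big),$$
where $B_0=b+3\Delta e^{2b}+1$. There are $A^\ell$ words of length $\ell$. Hence the words with $\ell>B_0rk/q$ contribute in total at most
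$$2e^{-rk/q}\le2\exp(-q^{-q}Tk).$$

Let $\Fam_j$ consist of the explorations attached to $j$ and to the admissible words of length at most $B_0r_jk/q$. Their number is at most $A^{B_0r_jk/q+1}\le\exp(Br_jk/q)$, with $B=(B_0+1)\log A$. Summing the contributions of the long words over $j$ completes the proof.
\end{proof}

\section{Estimate for the number of hit particles}\label{apphits}

\begin{thm*}[recalled theorem \ref{hits}]
Let $T$ be large in terms of $\Delta,h,\eps,R,q$, let $r\in[q^{-q}T,T]$ and $k\le e^{-2\lambda T}n$. Then every exploration of size $k$ satisfies
$$\Pr\big(\textrm{it captures $C$ at scale $r$},\ J(C)\le6\Delta kT,\ H\ge\eps k\big)\le e^{-\eps\lambda rk/4}.$$
\end{thm*}

\begin{proof}
For $x\in S_i$, let $u(x)$ be the conditional probability, given $\Gs_{i-1}$, that $x$ is hit. Let $U$ be the sum of $u(x)$ over all explored particles. The sets $K^i_l$ of definition~\ref{dfhit} are $\Gs_{i-1}$-measurable. So lemma~\ref{catch}, applied to one block after another, gives for $a\ge0$
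\begin{equation}\label{superm}
\Ex\big[\exp(aH-e^aU);\ \textrm{complete}\big]\le1.
\end{equation}

Next I bound $U$ deterministically on the event that $C$ is captured and $J(C)\le6\Delta kT$. Define $K_l$ like $K^i_l$, but using all the particles of $C$. Then $K^i_l\subseteq K_l$ for every $i$, and
$$|K_l|\le\Delta^{R+1}(k+J(C))\le\kappa^2k,\qquad\textrm{where }\kappa=\sqrt{7\Delta^{R+2}T}.$$

A random walk that visits a set during $[l,l+1)$ stays at the point of its first such visit until time $l+1$ with conditional probability at least $e^{-\Delta}$. Therefore, for $x\in S_i$,
$$u(x)\le e^\Delta\sum_lp_{l+1}(x,K^i_l)\le e^\Delta\sum_lp_{l+1}(x,K_l),$$
where $l$ runs over the integers with $\lfloor r\rfloor\le l\le T$. The last expression does not depend on the block of $x$. The blocks are disjoint, so we may sum it over $x\in C$ and use \eqref{l2}:
$$U\le e^\Delta\sum_l\Big(e^{-\lambda(l+1)}\kappa k+\frac{\kappa^2k^2}{n}\Big).$$
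For large $T$ we have $\kappa k/n\le\kappa e^{-2\lambda T}\le e^{-\lambda(T+1)}$, so the second term in the bracket is at most the first. Hence
$$U\le\frac{2e^\Delta\kappa}{1-e^{-\lambda}}\,e^{-\lambda r}k.$$

Take $a=\lambda r/2$. Since $r\ge q^{-q}T$ and $\kappa$ is of order $\sqrt T$, we have $e^aU\le k$ for large $T$. By \eqref{superm}, the probability in the theorem is at most $\exp(k-\eps\lambda rk/2)$. This is at most $e^{-\eps\lambda rk/4}$ as soon as $q^{-q}T\ge4/(\eps\lambda)$.
\end{proof}

\end{document}
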